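\documentclass[leqno,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\girth}{\operatorname{girth}}
\newcommand{\Cstar}{\mathrm{C}^*}
\newcommand{\Cred}{\mathrm{C}^*_{\mathrm{red}}}
\newcommand{\redtimes}{\rtimes_{\mathrm{red}}}
\newcommand{\fb}{\partial_{\mathrm F}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\cont}{\mathrm{C}}
\newcommand{\contc}{\mathrm{C}_{\mathrm c}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bo}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

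\begin{document}

\begin{center}
  \textbf{\LARGE Quasitraces on reduced group C*-algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}{0.8\linewidth}
\textbf{Abstract}.
We show that Kaplansky's quasitrace conjecture, which fails for general
C*-algebras, holds for the reduced C*-algebra of every locally compact
group: all bounded $2$-quasitraces are traces. Hence a non-zero one exists
exactly when the amenable radical is open, which strengthens a theorem of
Kennedy and Raum. The conjecture also holds for every reduced crossed
product by a non-amenable group. An example shows that boundedness cannot
be dropped, even for finitely generated groups.
\end{minipage}
\end{center}

\section*{Introduction}

Finiteness properties of a C*-algebra are governed by its quasitraces. A
\emph{quasitrace} on $A$ is a map $\tau\colon A_+\to[0,\infty)$ that is
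bounded on the unit ball, satisfies $\tau(x^*x)=\tau(xx^*)$, is additive on
commuting elements, and extends to $M_2(A)_+$ with the same properties.
(These maps are also called bounded $2$-quasitraces.) It is a \emph{trace}
if it is additive on all of $A_+$. The conjecture that every quasitrace is a
trace, usually attributed to Kaplansky, was recently refuted by OpenAI
\cite{Ope26a}. Blackadar and R{\o}rdam give an account of the proof in
\cite{BR26}. There are even unital C*-algebras with a non-zero quasitrace
and no non-zero trace.

Kennedy and Raum \cite[Theorem 1]{KR17} proved that, for a locally compact
group $G$, non-zero traces on $\Cred(G)$ exist exactly when the amenable
radical $\Rad(G)$ is open, and that they then factor through the conditional
expectation onto $\Cred(\Rad(G))$. This extended work of Forrest, Spronk and
Wiersma \cite{FSW17} on compactly generated groups, and of Breuillard,
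Kalantar, Kennedy and Ozawa \cite{BKKO17} on discrete groups. To our
knowledge, the same statement for quasitraces has been available only under
additional hypotheses. One is exactness of $\Cred(G)$, since Haagerup
\cite{Haa14} proved that quasitraces on unital exact C*-algebras are traces.
Another is Robert's selflessness \cite{Rob25}, which has been established
for large classes of C*-simple groups \cite{AGKEP25,Oza25}.

The purpose of this note is to show that no hypothesis is needed.

\begin{theorem}\label{thm:main}
For every locally compact group $G$, every quasitrace on $\Cred(G)$ is a
trace. In particular, non-zero quasitraces on $\Cred(G)$ exist exactly when
$\Rad(G)$ is open, and in this case all of them factor through the canonical
conditional expectation onto $\Cred(\Rad(G))$.
\end{theorem}

For example, if $G$ is discrete with trivial amenable radical, then the
canonical trace is the only normalized quasitrace on $\Cred(G)$. This
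applies to every C*-simple discrete group.

For amenable groups Theorem \ref{thm:main} follows from Haagerup's theorem.
For all other groups it is non-amenability itself that forces additivity,
and it does so with arbitrary coefficients.

\begin{theorem}\label{thm:crossed}
A locally compact group $G$ is non-amenable if and only if, for every
continuous action of $G$ on a C*-algebra $B$, every quasitrace on
$B\redtimes G$ is a trace.
\end{theorem}

Our starting point is the random matrix proof of Haagerup's theorem by
Haagerup and Thorbj{\o}rnsen \cite{HT99}. There, exactness is needed to
control a Gaussian matrix with operator coefficients. We only control such a
matrix on vector-valued functions on $G$ having few non-zero coordinates at
each point. For these, the restricted isometry property of Cand\`es and Tao
\cite{CT05} suffices. Non-amenability provides enough such functions, by
splitting suitable translation operators into a part with sparse rows and a
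part with sparse columns. For free groups this splitting appears in
\cite{HP93}, and Ozawa \cite{Oza25} uses it to prove selflessness. We do not
claim the idea of pairing it with random vectors that are almost orthonormal
on small index sets: as we recall it, this is the mechanism in the solution
of Dixmier's problem \cite{Ope26b}. No result of that paper is used here.

Since quasitraces are obstructions to stability, Theorem \ref{thm:main}
turns the criterion of Kennedy and Raum into a dichotomy. We write $\cZ$ for
the Jiang--Su algebra.

\begin{corollary}\label{cor:stable}
For a second countable locally compact group $G$, exactly one of the
following holds: $\Rad(G)$ is open, or $\Cred(G)\otimes\cZ$ is stable.
\end{corollary}

One may also consider lower semicontinuous quasitraces with values in
$[0,\infty]$, as in \cite[Section 4]{ERS11}. It is natural to hope that
Theorem \ref{thm:main} extends to them. This is false.

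\begin{theorem}\label{thm:unbounded}
There is a finitely generated group $\Lambda$ such that the full C*-algebra
$\Cstar(\FF_2)$ of the free group is isomorphic to a corner of a quotient of
$\Cred(\Lambda)$. Consequently, $\Cred(\Lambda)$ has a lower semicontinuous
$[0,\infty]$-valued quasitrace that is not additive.
\end{theorem}

The counterexample to Kaplansky's conjecture is used only for the ``if''
part of Theorem \ref{thm:crossed} and the second sentence of Theorem
\ref{thm:unbounded}. Two questions are not settled here. We do not know
whether $\cZ$ can be removed from Corollary \ref{cor:stable}, or whether
Theorem \ref{thm:main} extends to unbounded quasitraces that are densely
finite. Both concern only non-discrete groups.

\section*{Proof of Theorems \ref{thm:main} and \ref{thm:crossed}}

For positive matrices $a,b$ over a C*-algebra $A$, write $a\precsim b$ if
$a$ is a norm limit of elements $r^*br$. We use two standard facts. If
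$\|a-b\|<t$, then $(a-t)_+\precsim b$. If $a\precsim b$ and $t>0$, then
$(a-t)_+\precsim(b-s)_+$ for some $s>0$. By a \emph{dimension function} we
mean a map $d\colon\bigcup_nM_n(A)_+\to[0,\infty)$ that is bounded on $A_+$,
monotone for $\precsim$, additive on direct sums, and satisfies
$d(a)=\sup_{t>0}d((a-t)_+)$. By Blackadar and Handelman
\cite[Section II]{BH82}, quasitraces are continuous, extend to all matrix
algebras, and correspond bijectively to dimension functions via
\begin{equation}\label{eq:correspondence}
  d_\tau(a)=\lim_{n\to\infty}\tau(a^{1/n}),
  \qquad
  \tau(a)=\int_0^\infty d_\tau((a-t)_+)\,\mathrm dt .
\end{equation}
See also \cite[Proposition 4.2]{ERS11}.

The first lemma is standard. We need it because the unitaries of a
non-discrete group are only multipliers of its C*-algebra.

\begin{lemma}\label{lem:extension}
Every quasitrace $\tau$ on a C*-algebra $A$ extends to a quasitrace on the
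multiplier algebra $\rM(A)$.
\end{lemma}

\begin{proof}
For a positive matrix $x$ over $\rM(A)$, let $d(x)$ be the supremum of
$d_\tau(z)$ over all positive matrices $z$ over $A$ with $z\precsim x$. We
claim that
\[
  d(x)=\sup_e d_\tau(exe),
\]
where $e$ runs through an approximate unit of $A$, acting diagonally. One
inequality follows from $exe\precsim x$. For the other, let $z\precsim x$
and $t>0$, and choose $r$ with $\|z-r^*xr\|<t$. After multiplying $r$ on the
right by an element of the approximate unit, we may assume that its entries
lie in $A$. Then $\|z-r^*exer\|<t$ for some $e$, so that
$d_\tau((z-t)_+)\le d_\tau(exe)$. This proves the claim.

By its definition, $d$ is monotone, is superadditive on direct sums, and
satisfies $d(x)=\sup_{s>0}d((x-s)_+)$. By the claim, it is subadditive on
direct sums, is bounded on $\rM(A)_+$, and extends $d_\tau$. So $d$ is a
dimension function, and the associated quasitrace extends $\tau$.
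\end{proof}

Non-amenability enters only through the next lemma. We call a family of $n$
subsets of $G$ \emph{$\rho$-sparse} if every point lies in at most $\rho n$
of them.

\begin{lemma}\label{lem:sparse}
Let $G$ be a non-amenable locally compact group and let $\rho>0$. For
arbitrarily large $n$, there are $g_1,\dots,g_n\in G$ and Borel sets
$C_1,\dots,C_n\subset G$ such that both the sets $C_i$ and the sets
$D_i=g_i^{-1}(G\setminus C_i)$ form $\rho$-sparse families.
\end{lemma}

\begin{proof}
Let $\lambda$ be the left regular representation. There is a finite
symmetric set $S\subset G$ containing the identity such that
$\|\sum_{s\in S}\lambda(s)\|<|S|$. Otherwise there would be a net of unit
vectors $\xi\in\rL^2(G)$ with $\|\lambda(s)\xi-\xi\|\to0$ for all $s\in G$,
and a cluster point of the functions $|\xi|^2$ would be an invariant mean on
$\rL^\infty(G)$. Let $g_1,\dots,g_n$ list the $n=|S|^l$ products of $l$
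elements of $S$, with repetitions. This list is invariant under inversion,
and for all large $l$ the operator $T=\frac1n\sum_i\lambda(g_i)$ has norm
less than $\rho$.

Let $G_0$ be an open $\sigma$-compact subgroup containing $S$, and let
$f_0\in\rL^2(G_0)$ be strictly positive. Then
$f_1=\sum_{t\ge0}\rho^{-t}T^tf_0\in\rL^2(G_0)$ satisfies $f_1>0$ and
$Tf_1\le\rho f_1$ almost everywhere. Fix a non-zero $\phi\in\contc(G_0)_+$
and put $f(x)=\int_{G_0}f_1(xy)\phi(y)\,\mathrm dy$ for $x\in G_0$. Extend
$f$ to $G$ by $f(xr)=f(x)$, where $r$ runs through representatives of the
cosets $G_0r$. Then $f\colon G\to(0,\infty)$ is continuous, and
\[
  \sum_{i=1}^nf(g_ix)=\sum_{i=1}^nf(g_i^{-1}x)\le\rho nf(x)
  \qquad\text{for all }x\in G .
\]
Put $C_i=\{x\mid f(g_i^{-1}x)\ge f(x)\}$. Then
$D_i=\{x\mid f(g_ix)>f(x)\}$, and the displayed inequality shows that both
families are $\rho$-sparse.
\end{proof}

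For $I\subset\{1,\dots,n\}$, let $p_I\in M_n(\CC)$ be the projection onto
the coordinates in $I$.

\begin{lemma}\label{lem:matrices}
Let $m,L\ge1$ be integers and let $\eps>0$. There is $\rho>0$ such that for
all sufficiently large $n$ there are an integer $k\ge1$ and matrices
$V_1,\dots,V_m\in M_{k\times n}(\CC)$ and $W\in M_{n\times Lk}(\CC)$ with
the following properties. Let $V\in M_{mk\times n}(\CC)$ be the column
formed by the $V_j$. Then, whenever $|I|\le2\rho n$,
\begin{enumerate}
\item[(a)] $\|p_I(V_j^*V_j-1)p_I\|\le\eps$ for all $j$;
\item[(b)] $\|W\xi\|\ge(1-\eps)\|\xi\|$ for all $\xi$, and
  $\|p_IW\|\le\eps$;
\item[(c)] $\|V\|\,\|p_IW\|\le\sqrt L+\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be an $N\times s$ matrix of independent real standard Gaussian
variables and let $t>0$. By \cite[Theorem II.13]{DS01}, with probability at
least $1-2\exp(-t^2/2)$ every unit vector $\xi$ satisfies
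\begin{equation}\label{eq:gauss}
  \sqrt N-\sqrt s-t\le\|\Omega\xi\|\le\sqrt N+\sqrt s+t .
\end{equation}

Fix $0<\theta<1/2$. Choose $0<\rho\le\theta^4/2$ so small that, for every
$n$, there are at most $\exp(\theta^4n/4)$ sets $I$ with $|I|\le2\rho n$.
This is possible because their number is at most
$(\mathrm e/2\rho)^{2\rho n}$. Put $k=\lceil\theta^2n\rceil$ and
$t=\theta\sqrt k$, so that $\sqrt{|I|}\le t$ for all these sets. Let the
entries of $\sqrt k\,V$ and $\sqrt n\,W$ be independent real standard
Gaussian variables.

Apply \eqref{eq:gauss} to these two matrices, to the submatrices of
$\sqrt k\,V_j$ with columns in $I$, and to the submatrices of $\sqrt n\,W$
with rows in $I$. The probability that any of these estimates fails is at
most
\[
  2\bigl(2+(m+1)\exp(\theta^4n/4)\bigr)\exp(-\theta^4n/2),
\]
which is less than $1$ for large $n$. Writing $\kappa=\sqrt{k/n}$, we obtain
matrices with
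\begin{align*}
  \|p_I(V_j^*V_j-1)p_I\|&\le4\theta+4\theta^2,
  &\|W\xi\|&\ge\bigl(1-(\sqrt L+\theta)\kappa\bigr)\|\xi\|,\\
  \|p_IW\|&\le(\sqrt L+2\theta)\kappa,
  &\|V\|&\le\kappa^{-1}+\sqrt m+\theta .
\end{align*}
Since $\kappa\le2\theta$ for large $n$, properties (a)--(c) hold if $\theta$
is small enough in terms of $m$, $L$ and $\eps$.
\end{proof}

We now combine the last two lemmas. The result takes the place of exactness.

\begin{lemma}\label{lem:key}
Let $A=B\redtimes G$ with $G$ non-amenable, and let $L\ge1$ be an integer.
Suppose that $a_1,\dots,a_m\in A+\CC1\subset\rM(A)$ are positive
contractions with $a_1+\dots+a_m\ge L+1$. Then for some $k\ge1$ we have,
over $\rM(A)$,
\[
  1_{Lk}\precsim\bigoplus_{j=1}^m1_k\otimes a_j .
\]
\end{lemma}

\begin{proof}
Represent $B$ faithfully and non-degenerately on a Hilbert space $\cH$, and
let $(\pi,u)$ be the associated regular covariant representation on
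$H=\rL^2(G,\cH)$. Then $\rM(A)\subset\bo(H)$ contains the left translations
$u_g$. For a Borel set $E\subset G$, let $P(E)$ be multiplication by its
indicator function. It commutes with $\pi(B)$, and $u_gP(E)=P(gE)u_g$. We
identify a scalar matrix $X$ with $X\otimes1_H$.

Choose $0<\delta<1/(4m)$ such that
\begin{equation}\label{eq:delta}
  c:=(1-2\delta)\sqrt{L+1-4m\delta}-\sqrt L-\delta>0 .
\end{equation}
Pick $\mu_j\in\CC$ and $f_j\in\contc(G,B)$ such that
$a_j'=\mu_j+\int_G\pi(f_j(g))u_g\,\mathrm dg$ satisfies
$\|a_j-a_j'\|\le\delta$. Next, choose $0<\eps\le\delta$ with
$\eps(|\mu_j|+\|f_j\|_1)\le\delta$ for all $j$. Let $\rho$ be given by Lemma
\ref{lem:matrices}. Apply Lemma \ref{lem:sparse} with this $\rho$, taking
$n$ so large that the matrices $V_j$ and $W$ exist. On $\CC^n\otimes H$,
define
\[
  U=\diag(u_{g_i}),\qquad C=\diag(P(C_i)),\qquad
  C^g=\diag(P(gC_i)),\qquad D=\diag(P(D_i)).
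\]
The definition of $D_i$ gives $U=CU+UD$.

Put $\Theta_j=V_j^*V_j-1$ and $I(x)=\{i\mid x\in C_i\}$. The operator
$C\Theta_jC^g$ is multiplication by the matrix-valued function
$x\mapsto p_{I(x)}\Theta_jp_{I(g^{-1}x)}$. Since
$|I(x)\cup I(g^{-1}x)|\le2\rho n$, property (a) shows that
$\|C\Theta_jC^g\|\le\eps$ for every $g\in G$. Therefore
\[
  C(\Theta_j\otimes a_j')C
  =\mu_jC\Theta_jC
   +\int_GC\Theta_jC^g\,\bigl(1_n\otimes\pi(f_j(g))u_g\bigr)\,\mathrm dg
\]
has norm at most $\delta$. Moreover $\|V_jC\|^2\le1+\eps\le2$, so
\[
  \|C(\Theta_j\otimes(a_j-a_j'))C\|\le(\|V_jC\|^2+1)\delta\le3\delta .
\]
Hence $\|C(\Theta_j\otimes a_j)C\|\le4\delta$. Put
$a=\bigoplus_j1_k\otimes a_j$ and $Z=a^{1/2}V$. Then $\|Z\|\le\|V\|$ and
\begin{equation}\label{eq:lower}
  CZ^*ZC=\sum_{j=1}^mC(V_j^*V_j\otimes a_j)C\ge(L+1-4m\delta)\,C .
\end{equation}

The operator $DW$ is multiplication by a function whose values have the form
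$p_IW$ with $|I|\le\rho n$. So (b) and (c) give $\|DW\|\le\delta$ and
$\|ZUDW\|\le\sqrt L+\delta$. For a unit vector $\xi\in\CC^{Lk}\otimes H$, it
follows that
\[
  \|CUW\xi\|\ge\|W\xi\|-\|DW\xi\|\ge1-2\delta .
\]
By \eqref{eq:lower} and \eqref{eq:delta},
\[
  \|ZUW\xi\|\ge\|ZCUW\xi\|-\|ZUDW\xi\|\ge c .
\]
Thus $y=VUW$ satisfies $y^*ay\ge c^21_{Lk}$. The entries of $y$ are linear
combinations of the $u_{g_i}$, so $r=y(y^*ay)^{-1/2}$ is a matrix over
$\rM(A)$, and $r^*ar=1_{Lk}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crossed}]
Let $G$ be non-amenable and let $\tau$ be a non-zero quasitrace on
$A=B\redtimes G$. Extend it to $\rM(A)$ by Lemma \ref{lem:extension},
normalize it so that $\tau(1)=1$, and write $d=d_\tau$. We first show that,
for positive $b_1,b_2,b_3\in A+\CC1$,
\begin{equation}\label{eq:partition}
  b_1+b_2+b_3=1\quad\Longrightarrow\quad\tau(b_1)+\tau(b_2)+\tau(b_3)\ge1 .
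\end{equation}
Fix $N\ge2$ and put $h_l(s)=\min\{1,(Ns-l)_+\}$ for $0\le l<N$. Then
$\sum_lh_l(s)=Ns$ on $[0,1]$, so the positive contractions $h_l(b_i)$ add up
to $N$. Lemma \ref{lem:key}, with $L=N-1$, yields
$N-1\le\sum_{i,l}d(h_l(b_i))$. On the other hand,
$h_l(b_i)\precsim(b_i-l/N)_+$, and the function $t\mapsto d((b_i-t)_+)$ is
non-increasing and bounded by $1$. So \eqref{eq:correspondence} gives
\[
  \sum_{l=0}^{N-1}d(h_l(b_i))
  \le1+N\int_0^1d((b_i-t)_+)\,\mathrm dt=1+N\tau(b_i).
\]
Hence $N-1\le3+N\sum_i\tau(b_i)$, and \eqref{eq:partition} follows on
letting $N\to\infty$.

Now let $a,b\in A_+$, scaled so that $a+b\le1$. Recall that
$\tau(1-x)=1-\tau(x)$ for $0\le x\le1$. Applying \eqref{eq:partition} to the
triples
\[
  (a,\ b,\ 1-a-b)
  \qquad\text{and}\qquad
  \Bigl(\frac{1-a}2,\ \frac{1-b}2,\ \frac{a+b}2\Bigr)
\]
gives $\tau(a+b)\le\tau(a)+\tau(b)$ and $\tau(a+b)\ge\tau(a)+\tau(b)$,
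respectively. So $\tau$ is a trace.

For the converse, let $G$ be amenable. By \cite{Ope26a}, or
\cite[Theorem 2.1]{BR26}, there is a unital C*-algebra $B$ with a
non-additive quasitrace. Let $G$ act trivially on $B$. The trivial
representation of $G$ induces a surjection
$B\redtimes G=B\otimes\Cred(G)\to B$, and the quasitrace pulls back to a
non-additive one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\tau$ be a quasitrace on $\Cred(G)$. If $G$ is non-amenable, then
$\tau$ is a trace by Theorem \ref{thm:crossed} with $B=\CC$. If $G$ is
amenable, then $\Cred(G)+\CC1$ is unital and nuclear. Since $\tau$ extends
to this algebra by Lemma \ref{lem:extension}, it is a trace by Haagerup's
theorem \cite{Haa14}. The remaining assertions now follow from
\cite[Theorem 1]{KR17}, as recalled in the introduction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
Write $A=\Cred(G)$. If $\Rad(G)$ is open, then $A\otimes\cZ$ has a tracial
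state, so it is not stable.

Suppose that $\Rad(G)$ is not open. A separable $\cZ$-stable C*-algebra is
stable if it has no non-zero quasitrace and no non-zero unital quotient, by
\cite[Theorem 3.6]{HRW07} and \cite[Theorem 4.5]{Ror04}. Note that
$A\otimes1$ contains an approximate unit of $A\otimes\cZ$. Every quasitrace
on $A\otimes\cZ$ vanishes on $A\otimes1$ by Theorem \ref{thm:main}, and is
therefore zero. Also, the image of $A\otimes1$ in a unital quotient of
$A\otimes\cZ$ contains the unit. So it remains to rule out a surjection $q$
from $A$ onto a non-zero unital C*-algebra.

We use the boundary argument of \cite{BKKO17,KR17}, in the form given in
\cite{Haa16}. Extend $q$ to $\rM(A)$ and choose $a\in A$ with $q(a)=1$. The
map $g\mapsto q(u_g)=q(u_ga)$ is norm continuous, so
$O=\{g\in G\mid\|q(u_g)-1\|<1/2\}$ is a conjugation invariant neighbourhood
of the identity. Let $\fb G$ be the Furstenberg boundary. Take a state on
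$\rM(A)$ that factors through $q$, and extend it to a state $\varphi$ on
$\rM(\cont(\fb G)\redtimes G)$.

Fix $x\in\fb G$. By minimality and strong proximality, some weak* limit
$\psi$ of states $\varphi(u_s\,\cdot\,u_s^*)$ restricts to evaluation at $x$
on $\cont(\fb G)$. In particular $\cont(\fb G)$ lies in the multiplicative
domain of $\psi$. For $g\in O$ we have $|\psi(u_g)-1|\le1/2$ and
\[
  h(x)\psi(u_g)=\psi(hu_g)=\psi(u_g)h(gx)
  \qquad\text{for all }h\in\cont(\fb G),
\]
so $gx=x$. Thus $O$ lies in the kernel of the action on $\fb G$. This kernel
is $\Rad(G)$ by \cite[Proposition 7]{Fur03}. Hence $\Rad(G)$ is open, a
contradiction.
\end{proof}

\section*{Proof of Theorem \ref{thm:unbounded}}

The construction combines the projections obtained from expanders by Higson,
Lafforgue and Skandalis \cite{HLS02} with Willett's use of finite quotients
of $\FF_2$ in \cite{Wil15}. It relies on the following results. A labelling
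of a graph is \emph{reduced} if non-backtracking paths carry freely reduced
words.

\begin{enumerate}
\item[(i)] If $c_1,c_2$ freely generate a subgroup of $\SL_2(\ZZ)$, then for
  large primes $p$ they generate $\SL_2(\ZZ/p)$, and the resulting Cayley
  graphs form an expander family \cite[Theorem 1]{BG08}.
\item[(ii)] Let $X_j$ be finite connected graphs of bounded degree, with
  girth tending to infinity and bounded ratio of diameter to girth. After
  passing to a subsequence, $\bigsqcup_jX_j$ has a reduced labelling by a
  finite set such that a non-backtracking path in $X_j$ of length at least
  $\girth(X_j)/6$ shares its label with no other path in the union
  \cite[Theorem 2.7]{Osa20}.
\item[(iii)] Let $Y$ be a graph with a reduced labelling by a set $S$. A
  \emph{piece} is a path whose label is carried by two paths that are not
  related by a label-preserving automorphism of $Y$. Suppose that every
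  piece contained in a simple closed path $\gamma$ has length less than
  $|\gamma|/6$. Then each component of $Y$ embeds isometrically, with its
  labels, as a convex subgraph of the Cayley graph of
  $\langle S\mid\text{labels of simple closed paths in }Y\rangle$
  \cite[Lemma 2.15]{GS18}.
\item[(iv)] The norm of $\Cstar(\FF_2)$ is the supremum of the norms in the
  unitary representations with finite image \cite[Theorem 2.2]{LS04}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:unbounded}]
We begin by constructing the group. Let
$F=\langle a_1,a_2,c_1,c_2\rangle\subset\SL_2(\ZZ)$ be free of rank four.
The Cayley graph of $\SL_2(\ZZ/p)$ with respect to these four generators has
diameter $O(\log p)$ by (i). Its girth is at least a constant multiple of
$\log p$, because the entries of a word grow at most exponentially in its
length. So there are primes $p_j\to\infty$ such that the Cayley graphs $X_j$
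of $P_j=\SL_2(\ZZ/p_j)$ have a labelling as in (ii). We refine it so that
the label $s$ of an edge from $x$ to $xw$, where
$w\in\{a_1,a_2,c_1,c_2\}$, also records the generator $\bar s=w$. Let $S$ be
the finite set of labels that occur.

Let $Q_j$ be the quotient of $\FF_2=\langle a_1,a_2\rangle$ by the
intersection of its subgroups of index at most $j$. Map $F$ to $Q_j$ by
sending $c_1$ and $c_2$ to the identity. Since $c_1,c_2$ generate $P_j$, the
diagonal map $F\to P_j\times Q_j$ is onto. The Cayley graph $Y_j$ of
$P_j\times Q_j$ covers $X_j$, and we give it the pulled back labelling. The
group $Q_j$ acts on $Y_j$ by label-preserving automorphisms, transitively on
each fibre.

Consider a non-backtracking path in $Y_j$ of length at least
$\girth(X_j)/6$. By (ii), every path in $Y=\bigsqcup_iY_i$ with the same
label has the same projection to $X_j$, and hence is a $Q_j$-translate of
it. So such a path is not a piece. As $\girth(Y_j)\ge\girth(X_j)$, the graph
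$Y$ satisfies the hypothesis of (iii). Let $\Gamma$ be the resulting group,
and regard each $Y_j$ as a convex subgraph of its Cayley graph. We set
$\Lambda=(\ZZ/2)\wr\Gamma$. It is generated by $S$ and the generator
$\sigma$ of the copy of $\ZZ/2$ at the identity.

Next we define the quotient. Let $\pi_j$ be the representation of $\Lambda$
on $\ell^2(\Gamma)$ in which $\Gamma$ acts by right translation, and
$\sigma$ acts as multiplication by $1$ on $Y_j$ and by $-1$ elsewhere. It is
induced from a character of the abelian subgroup $\bigoplus_\Gamma\ZZ/2$, so
it extends to $\Cred(\Lambda)$. Fix a free ultrafilter $\omega$. The $\pi_j$
define a $*$-homomorphism $\pi$ into the norm ultraproduct
$\prod_\omega\bo(\ell^2(\Gamma))$. Let $A=\pi(\Cred(\Lambda))$ and
$e=\pi((1+\sigma)/2)$. Then
\[
  eAe\subset\prod\nolimits_\omega\bo(\ell^2(P_j\times Q_j)).
\]

We claim that $eAe$ is generated by the elements $t_s=e\pi(s)e$ with
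$s\in S\cup S^{-1}$, together with its unit $e$. Indeed, if $s_1\cdots s_l$
is a geodesic word for $g\in\Gamma$, then convexity gives
$e\pi(g)e=t_{s_1}\cdots t_{s_l}$. Moreover, $\pi(g\sigma g^{-1})$ commutes
with $e$, and
\[
  e\pi(g\sigma g^{-1})=2(e\pi(g)e)(e\pi(g)e)^*-e .
\]
Every element of $\Lambda$ is a product of such conjugates of $\sigma$
followed by an element of $\Gamma$, so the claim follows.

For $w\in F$, let $v_w$ be the element of the ultraproduct given by right
translation by $w$ on each $P_j\times Q_j$. Let $\Phi$ be the algebra given
by bounded sequences of multiplication operators that depend only on the
$P_j$-coordinate. It is normalized by every $v_w$. For $s\in S$, convexity
gives $t_s=\phi_sv_{\bar s}$, where $\phi_s\in\Phi$ is the indicator of the
vertices with an outgoing edge labelled $s$. In particular
$v_w=\sum_{\bar s=w}t_s$ for each of the four generators $w$. Thus
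\begin{equation}\label{eq:corner}
  \{v_w\mid w\in F\}\subset eAe\subset
  \overline{\operatorname{span}}\{\phi v_w\mid\phi\in\Phi,\ w\in F\}.
\end{equation}

We can now identify the corner. By (i), the number $1$ is isolated in the
spectrum of $\frac14(v_{c_1}+v_{c_1}^*+v_{c_2}+v_{c_2}^*)$. The associated
spectral projection $z\in eAe$ is represented by the projections onto
$\CC1\otimes\ell^2(Q_j)$. It commutes with every $v_w$. For
$\phi=(\phi_j)\in\Phi$, the element $z\phi z$ is the scalar multiple of $z$
given by the limit along $\omega$ of the averages of the $\phi_j$. By
\eqref{eq:corner}, $zAz$ is the closed span of the elements $zv_w$, and
these are represented by the regular representations of the groups $Q_j$.
Hence $zAz$ is the completion of $\CC[\FF_2]$ in the norm
$\lim_\omega\|\cdot\|_{\Cstar(Q_j)}$. Every finite quotient of $\FF_2$ is a
quotient of all but finitely many $Q_j$, so (iv) shows that
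$zAz\cong\Cstar(\FF_2)$.

Finally, by \cite{Ope26a,BR26} there are a unital C*-algebra, a quasitrace
$\tau$ on it, and positive contractions $a,b$ with
$\tau(a+b)\ne\tau(a)+\tau(b)$. The algebra $\Cstar(1,a,b)$ is generated by
the unitaries $\exp(\mathrm ia)$ and $\exp(\mathrm ib)$, so it is a quotient
of $zAz$. Thus $zAz$ has a non-additive quasitrace. Lower semicontinuous
$[0,\infty]$-valued quasitraces correspond to functionals on the Cuntz
semigroup \cite[Proposition 4.2]{ERS11}. Since $zAz$ is a full corner of the
ideal generated by $z$, its Cuntz semigroup is an ideal in that of $A$, and
a functional on it extends by the value $\infty$ outside this ideal. So the
quasitrace extends to a lower semicontinuous quasitrace on $A$. Its
composition with $\pi$ is not additive, because positive elements lift to
positive elements.
\end{proof}

\end{document}
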